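\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\me}[1]{\mathrm{e}^{#1}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\cj}{\mathcal{J}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\kat}{\kappa_{\rm at}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Relativistic matter with moving nuclei]{Stability of relativistic matter with moving nuclei beyond the critical Hardy coupling}
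\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  Pseudorelativistic matter with clamped nuclei collapses when $Z\alpha>2/\pi$, that is, for $Z\geq88$. We prove that with nuclei of any finite mass it is stable of the second kind for $Z\alpha\leq1$ and $\alpha\leq1/128$. At the physical value of $\alpha$ this covers all $Z\leq137$. We also show that, as $\alpha\to0$, the stability threshold of bulk matter is exactly that of a single recoiling atom.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}
\label{s:introduction}

We study $N$ electrons and $K$ nuclei in $\R^3$ which interact by Coulomb forces and which all have relativistic kinetic energy. In units with $\hbar=c=1$, the Hamiltonian is
\begin{align}
  \label{eq:H}
  H_{N,K} := \sum_{i=1}^N\Big(\sqrt{p_i^2+m^2}-m\Big)+\sum_{k=1}^K\Big(\sqrt{P_k^2+M_k^2}-M_k\Big)+\alpha V_C,
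\end{align}
where $p_i=-i\nabla_{x_i}$, $P_k=-i\nabla_{R_k}$, and
\begin{align*}
  V_C := \sum_{i<j}\frac1{|x_i-x_j|}-\sum_{i,k}\frac{Z_k}{|x_i-R_k|}+\sum_{k<l}\frac{Z_kZ_l}{|R_k-R_l|}.
\end{align*}
The masses $m,M_k$ and the charges $Z_k$ belong to $[0,\infty)$, and $\alpha>0$ is the fine structure constant, whose physical value is about $1/137.036$. The Hilbert space is $\bigwedge^NL^2(\R^3;\C^q)\otimes L^2(\R^{3K})$, with $q=2$ for physical electrons. No symmetry is imposed on the nuclei, so our lower bounds hold for nuclei of any statistics. Operator inequalities are meant for the quadratic forms on $H^{1/2}$. The system is \emph{stable of the second kind} if $H_{N,K}$ is bounded from below by a constant times $N+K$.

The basic tool for such operators is the sharp inequality of Kato \cite{Kato} and Herbst \cite{Herbst},
\begin{align}
  \label{eq:kato}
  |p|\geq\frac{2}{\pi|x|}\quad\text{in } L^2(\R^3).
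\end{align}
For $\kappa>2/\pi$, the Hardy operator $|p|-\kappa/|x|$ is unbounded from below. In the theory of stability it is customary to discard the second sum in \eqref{eq:H}, that is, to clamp the nuclei. Then $Z_k\alpha\leq2/\pi$ is necessary. After the work of Daubechies and Lieb \cite{DL}, Conlon \cite{Conlon}, and Fefferman and de la Llave \cite{FdlL}, Lieb and Yau \cite{LY} proved that this condition is also sufficient if $q\alpha\leq1/47$. Frank, Lieb, and Seiringer \cite{FLS} included magnetic fields; see also \cite{LLS} and the monograph \cite{LS}. The theory therefore stops at $Z=87$. The same restriction appears in the study of the electron density of large relativistic atoms \cite{FMSS,FM}, which motivates the analysis of Hardy operators in angular momentum channels by Bogdan and Merz \cite{BMgs,BMheat}.

The discarded term, however, has the same homogeneity at short distances as the remaining ones, however large the nuclear mass may be. For one electron and one nucleus it doubles the critical coupling to $4/\pi$. If $N$ electrons share it equally, then \eqref{eq:kato} gives the sufficient condition $Z\alpha\leq(1+1/N)\,2/\pi$ for an atom, and the gain disappears as $N\to\infty$. We are not aware of an earlier stability result for \eqref{eq:H} with a fixed $Z\alpha>2/\pi$ and arbitrary $N$, even for $K=1$. Our main result says that, for fermions, a gain large enough for the whole periodic table survives in bulk matter.

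\begin{theorem}
  \label{mainresult}
  Let $q=2$, $\alpha\leq1/128$, and $Z_k\alpha\leq1$ for all $k$. Then, for all $N$ and $K$,
  \begin{align}
    \label{eq:main}
    \ch_{N,K}:=\sum_{i=1}^N|p_i|+\sum_{k=1}^K|P_k|+\alpha V_C\geq0.
  \end{align}
  Consequently, $H_{N,K}\geq-mN-\sum_kM_k$.
\end{theorem}

We can also identify the exact threshold for small $\alpha$. Let $\kat(q)$ be the largest $\kappa$ such that, for every $N$,
\begin{align}
  \label{eq:atomic}
  |P|+\sum_{i=1}^N\Big(|p_i|-\frac{\kappa}{|x_i-R|}\Big)\geq0
  \quad\text{in } {\textstyle\bigwedge^N}L^2(\R^3;\C^q)\otimes L^2(\R^3).
\end{align}

\begin{theorem}
  \label{threshold}
  Let $q\in\N$. Then the following statements hold.\\
  \textup{(1)} We have $1\leq\kat(q)\leq4/\pi$ for $q\leq2$, and $(1+1/q)\,2/\pi\leq\kat(q)\leq4/\pi$ for $q\geq3$. Moreover, $\kat(q)\to2/\pi$ as $q\to\infty$.\\
  \textup{(2)} If $0<\kappa<\kat(q)$, then there is $\alpha_0>0$ such that \eqref{eq:main} holds for all $N$ and $K$ whenever $\alpha\leq\alpha_0$ and $Z_k\alpha\leq\kappa$ for all $k$.\\
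  \textup{(3)} If $\kappa>\kat(q)$, then there are $\alpha_0>0$ and $N$ such that $H_{N,1}$ is unbounded from below whenever $\alpha\leq\alpha_0$ and $Z_1\alpha\geq\kappa$.
\end{theorem}

The limit in (1) shows that recoil alone is not enough and that the Pauli principle is needed as well. It enters through the following improvement of \eqref{eq:kato} for fermions.

\begin{theorem}
  \label{fermihardy}
  Let $N\in\N$. In $\bigwedge^NL^2(\R^3;\C^2)$ we have
  \begin{align}
    \label{eq:fermihardy}
    \sum_{i=1}^N|p_i|\geq\frac4\pi\sum_{i=1}^N\frac1{|x_i|}-\frac56\Big(\sum_{i=1}^N\frac1{|x_i|^2}\Big)^{1/2}.
  \end{align}
  For $q\in\N$ and $\Lambda\in[0,\pi/6]$, in $\bigwedge^NL^2(\R^3;\C^q)$ we have
  \begin{align}
    \label{eq:fermihardyq}
    \sum_{i=1}^N|p_i|\geq\Big(\frac2\pi+\Lambda\Big)\sum_{i=1}^N\frac1{|x_i|}-\Lambda\sqrt q\,\Big(\sum_{i=1}^N\frac1{|x_i|^2}\Big)^{1/2}.
  \end{align}
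\end{theorem}

Let us explain the mechanism. Only the channel $\ell=0$ prevents $|p|$ from dominating $4/(\pi|x|)$, and in this channel the defect is of rank one on each length scale. By the Pauli principle, the defect of the whole electron cloud can then be charged to the innermost electron of each spin. Indeed, our proof only uses these electrons in the last sums in \eqref{eq:fermihardy} and \eqref{eq:fermihardyq}. The nucleus pays for them by a Hardy inequality in its own variable, with poles at the electrons.

\begin{remark}
  \label{limitations}
  (1) For $Z_k\alpha>2/\pi$, the lower bound on $H_{N,K}$ must grow linearly with the nuclear mass. Take $N=K=1$ and a test function on which $|p|-Z\alpha/|x-R|$ is negative. If we dilate it and use $\sqrt{P^2+M^2}-M\leq P^2/(2M)$, we obtain an energy below $-cM$, with $c>0$ depending only on $Z\alpha$. Thus Theorem~\ref{mainresult} is consistent with the collapse at $M=\infty$. It does not assert that the model gives realistic binding energies in this range.\\
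  (2) We do not determine the value of $\kat(2)$ within $[1,4/\pi]$, and we do not treat magnetic fields.
\end{remark}

\subsection*{Implications of Theorem~\ref{mainresult} and related work}

At the physical value of $\alpha$, Theorem~\ref{mainresult} applies to all $Z\leq137$, which is also the range of the one-particle Coulomb--Dirac operator. Let $T:=\sum_i|p_i|+\sum_k|P_k|$ and $Z:=\max_kZ_k$. For $q=2$, an equivalent form of \eqref{eq:main} is
\begin{align*}
  V_C\geq-\max\{128,Z\}\,T.
\end{align*}
Hence, if $\alpha<1/128$ and $Z\alpha<1$, then $\ch_{N,K}\geq cT$ with $c>0$ independent of $N$ and $K$. In particular, the form of $H_{N,K}$ is closed on $H^{1/2}$. It defines a self-adjoint many-body operator with point nuclei for every known element, without a cutoff or a spectral projection.

Earlier Hardy inequalities for fermions \cite{HHLT,FHLS} concern pair weights such as $\sum_{i<j}|x_i-x_j|^{-2s}$. The closest analogue of \eqref{eq:atomic} known to us is the theorem of Moser and Seiringer \cite{MS} on an impurity with point interactions in a nonrelativistic Fermi gas. There, too, a scale invariant attraction is stable uniformly in $N$, but the proof is different.

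We rely on several known ideas. The electrostatic inequality, the Voronoi geometry, and the localization formula in Section~\ref{s:threshold} are due to Lieb and Yau \cite{LY}. The symbol of the Hardy operator in a fixed channel appears in \cite{Herbst,LOR,Yafaev,BMgs}. Applying the Pauli principle to a local operator of rank one goes back to Dyson and Lenard \cite{DyL}; see also \cite{LNP}. Lemma~\ref{pointwiselt} is a local version of the inequality of Daubechies \cite{Daubechies}, proved in the spirit of Rumin \cite{Rumin}. Lemma~\ref{supersolution} is the usual ground state substitution \cite{FLShlt,BDK}.

\subsection*{Organization and notation}

Section~\ref{s:framework} collects reductions and known facts. In Sections~\ref{s:electrons} and~\ref{s:nuclei} we prove local Hardy inequalities for the electrons and for a nucleus; the former imply Theorem~\ref{fermihardy}. We combine them in Section~\ref{s:proof} to obtain Theorem~\ref{mainresult}, and we prove Theorem~\ref{threshold} in Section~\ref{s:threshold}. Two computations are placed in Appendix~\ref{a:auxiliary}.

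We write $a\wedge b$ and $a\vee b$ for the minimum and the maximum, $a_+:=a\vee0$, and $\R^4_+:=\R^3\times(0,\infty)$. If $B\subset\R^3$ is a ball, then $B^+\subset\R_+^4$ is the half-ball with base $B$. We abbreviate $\langle A\rangle_\psi:=\langle\psi,A\psi\rangle$.

\section{The framework}
\label{s:framework}

\subsection{Preliminaries}
\label{ss:preliminaries}

Since $|p|-m\leq\sqrt{p^2+m^2}-m\leq|p|$, it suffices to study $\ch_{N,K}$. By \eqref{eq:kato}, its form is continuous on $H^{1/2}$. Thus we may test it with functions in $C_c^\infty$ whose support avoids the sets $\{R_k=R_l\}$.

Next we remove the spin. We call a scalar function of $x_1,\ldots,x_N$, and possibly of further variables, \emph{$q$-fermionic} if $\{1,\ldots,N\}$ is divided into groups $I_1,\ldots,I_q$, possibly empty, and the function is antisymmetric in the variables of each group. Each spin component of an antisymmetric spinor is $q$-fermionic. Conversely, each $q$-fermionic function generates an antisymmetric spinor whose nonzero components are, up to sign, its permuted copies. So \eqref{eq:main}--\eqref{eq:fermihardyq} are equivalent to the same inequalities for $q$-fermionic functions, with which we work from now on.

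The form of $\ch_{N,K}$ is affine in each $Z_k$. As in \cite{DL}, to prove \eqref{eq:main} for all $Z_k\in[0,Z]$ it is therefore enough to consider $Z_k\in\{0,Z\}$. Uncharged nuclei can be dropped, so we may assume that all charges equal $Z$.

For $K\geq2$ we let
\begin{align*}
  D_k&:=\tfrac12\min_{l\neq k}|R_k-R_l|,\qquad B_k:=\{x:\,|x-R_k|<D_k\},\\
  \Gamma_k&:=\{x:\,|x-R_k|<|x-R_l|\text{ for all } l\neq k\}.
\end{align*}
The Voronoi cells $\Gamma_k$ are disjoint and $B_k\subset\Gamma_k$. Each $\Gamma_k$ misses a half-space at distance $D_k$ from $R_k$, over which the integral of $|x-R_k|^{-4}$ is $\pi/D_k$. Hence
\begin{align}
  \label{eq:threepi}
  \int_{\Gamma_k\setminus B_k}\frac{dx}{|x-R_k|^4}\leq\frac{3\pi}{D_k}.
\end{align}

\begin{theorem}[{\cite[Theorem~6]{LY}}]
  \label{electrostatic}
  Let $K\geq2$, $Z_1=\ldots=Z_K=Z$, and $\lambda\in(0,1)$. Then
  \begin{align*}
    V_C\geq-\sum_{i=1}^NW(x_i)+\frac{Z^2}8\sum_{k=1}^K\frac1{D_k},
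  \end{align*}
  where, for $x\in\Gamma_k$ and $r=|x-R_k|$,
  \begin{align*}
    W(x):=\frac Zr+
    \begin{cases}
      (2D_k)^{-1}(1-r^2/D_k^2)^{-1} & \text{if } r\leq\lambda D_k,\\
      (\sqrt{2Z}+1/2)/r & \text{if } r>\lambda D_k.
    \end{cases}
  \end{align*}
\end{theorem}

We use two representations of $|p|$. If $u\in H^{1/2}(\R^3)$ and $U(x,y):=(\me{-y|p|}u)(x)$ is its harmonic extension, then
\begin{align}
  \label{eq:forms}
  \langle u,|p|u\rangle=\frac1{2\pi^2}\iint\frac{|u(x)-u(x')|^2}{|x-x'|^4}\,dx\,dx'=\int_{\R_+^4}|\nabla U|^2\,dx\,dy.
\end{align}
Moreover, $U$ minimizes the last integral among all extensions of $u$; see, e.g., \cite{CS}. For $u\in C_c^\infty(\R^3)$, the function $U$ is bounded and smooth up to the boundary.

Finally, let $b\in(0,\infty]$, let $h$ be real and locally Lipschitz on $[0,b)$, and let $z\in C^1([0,b))$ with $h|z|^2\to0$ at $b$. Integrating $-(h|z|^2)'\leq|z'|^2+(h^2-h')|z|^2$ gives the trace inequality
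\begin{align}
  \label{eq:trace}
  h(0)|z(0)|^2\leq\int_0^b\big(|z'|^2+(h^2-h')|z|^2\big).
\end{align}

\subsection{Angular momentum decomposition}

Let $u\in C_c^\infty(\R^3)$. We expand $U$ in the spherical harmonics $Y_{\ell,m}$ and use logarithmic polar coordinates in the quarter plane:
\begin{align*}
  U(r\omega,y)=\frac1r\sum_{\ell,m}v_{\ell,m}(t,\beta)\,Y_{\ell,m}(\omega),\qquad r=\me t\cos\beta,\quad y=\me t\sin\beta.
\end{align*}
Here $t\in\R$ and $\beta\in[0,\pi/2]$. For $t\leq0$ we have $v_{\ell,m}=O(\me t\cos\beta)$, and the first derivatives of $v_{\ell,m}$ are $O(\me t)$.

\begin{lemma}
  \label{decomposition}
  If $B$ is the unit ball, then
  \begin{align*}
    \int_{B^+}|\nabla U|^2=\sum_{\ell,m}\int_{-\infty}^0E_\ell[v_{\ell,m}](t)\,dt,
    \qquad
    \int_B\frac{|u|^2}{|x|}=\sum_{\ell,m}\int_{-\infty}^0|v_{\ell,m}(t,0)|^2\,dt,
  \end{align*}
  where
  \begin{align*}
    E_\ell[v](t):=\int_0^{\pi/2}\Big(|\partial_tv-v|^2+|\partial_\beta v|^2+\Big(\frac{\ell(\ell+1)}{\cos^2\beta}-1\Big)|v|^2\Big)\,d\beta.
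  \end{align*}
\end{lemma}

\begin{proof}
  The second identity follows from the orthonormality of the $Y_{\ell,m}$. For the first one we also use $r^2\,dr\,dy=\me{4t}\cos^2\beta\,dt\,d\beta$. This gives, for each coefficient $v$, the integrand
  \begin{align*}
    |\partial_tv-v|^2+|\partial_\beta v+v\tan\beta|^2+\ell(\ell+1)|v|^2/\cos^2\beta.
  \end{align*}
  The middle term equals $|\partial_\beta v|^2-|v|^2+\partial_\beta(|v|^2\tan\beta)$, and $|v|^2\tan\beta$ vanishes at both endpoints.
\end{proof}

\section{Hardy inequalities for the electrons}
\label{s:electrons}

In this section the nucleus is fixed at the origin. We only use the Dirichlet integral over a half-ball, so that the estimates for different nuclei can later be added.

\subsection{One electron in a half-ball}

\begin{definition}
  A pair $(c,\Lambda)\in(0,4/\pi]\times[0,\infty)$ is \emph{admissible} if
  \begin{align*}
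    \nu\coth\frac{\pi\nu}2+\frac{\Lambda}{1+\nu^2}\geq c,\quad\nu\in\R.
  \end{align*}
\end{definition}

In the notation of \cite{BMheat}, $\nu\coth(\pi\nu/2)=\Phi_3^{(1)}(1+i\nu)$ and $4/\pi=\Phi_5^{(1)}(1)$. These two quantities come from the channels $\ell=0$ and $\ell=1$, respectively. The next lemma is proved in Appendix~\ref{a:auxiliary}.

\begin{lemma}
  \label{admissible}
  The pair $(4/\pi,\,0.648)$ is admissible, and so is $(2/\pi+\Lambda,\Lambda)$ for every $\Lambda\in[0,\pi/6]$.
\end{lemma}

For $a,b>0$ we define the normalized functions $\phi_b$ and the forms $\ck_a$ by
\begin{align*}
  \phi_b(x):=\frac{\one_{|x|<b}}{\sqrt{4\pi b}\,|x|},
  \qquad
  \ck_a:=\int_0^\infty|\phi_{b\wedge a}\rangle\langle\phi_{b\wedge a}|\,\frac{db}{b^2}.
\end{align*}
Thus $\phi_b$ is a truncation of the generalized ground state $1/|x|$ of \eqref{eq:kato}.

\begin{proposition}
  \label{onebody}
  Let $(c,\Lambda)$ be admissible, let $B$ be the unit ball, $u\in C_c^\infty(\R^3)$, and $v:=v_{0,0}$. Then
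  \begin{align}
    \label{eq:onebody}
    \begin{split}
      \int_{B^+}|\nabla U|^2
      &\geq c\int_B\frac{|u|^2}{|x|}-\Lambda\int_0^1\langle u,\ck_au\rangle\,8a^7\,da\\
      &\quad-\int_{-\infty}^0dt\,\me{8t}\int_{1/8}^{\pi/2}d\beta\,\Big(9+\frac{33}{64\beta^2}\Big)|v(t,\beta)|^2.
    \end{split}
  \end{align}
\end{proposition}

\begin{proof}
  By Lemma~\ref{decomposition} we can treat the channels separately.

  \emph{Step 1: $\ell\geq1$.} The function $w(\beta):=(\pi/2-\beta)/\cos\beta-\sin\beta$ is positive on $[0,\pi/2)$ and has a double zero at $\pi/2$. It satisfies
  \begin{align*}
    w''=(2/\cos^2\beta-1)\,w,\qquad w(0)=\pi/2,\qquad w'(0)=-2.
  \end{align*}
  For $h:=-w'/w$ we have $h^2-h'=w''/w$ and $h(0)=4/\pi$. So \eqref{eq:trace} gives $E_\ell[v_{\ell,m}](t)\geq\frac4\pi|v_{\ell,m}(t,0)|^2$ for all $\ell\geq1$. This suffices because $c\leq4/\pi$.

  \emph{Step 2: $\ell=0$, with a boundary term.} Write $E:=E_0[v]$ and $z(t):=v(t,0)$. Let $T<0$ and $a:=\me T$. We claim that
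  \begin{align}
    \label{eq:reflected}
    \int_{-\infty}^TE\,dt+\int_0^{\pi/2}|v(T,\beta)|^2\,d\beta\geq c\int_{-\infty}^T|z|^2\,dt-\Lambda\langle u,\ck_au\rangle.
  \end{align}
  Since $|\partial_tv-v|^2-|v|^2=|\partial_tv|^2-\partial_t|v|^2$, the left-hand side is the Dirichlet integral of $v$ over $(-\infty,T)\times(0,\pi/2)$. We reflect $v$ evenly across $t=T$ and take the unitary Fourier transform in $t$. Let $\zeta$ denote the transform of the reflected $z$. The minimum of $\int_0^{\pi/2}(|g'|^2+\nu^2|g|^2)$ under the conditions $g(0)=1$ and $g(\pi/2)=0$ is $\nu\coth(\pi\nu/2)$. So, by admissibility, the left-hand side of \eqref{eq:reflected} is at least
  \begin{align*}
    \frac12\int_\R\nu\coth\frac{\pi\nu}2\,|\zeta(\nu)|^2\,d\nu
    \geq c\int_{-\infty}^T|z|^2\,dt-\frac\Lambda2\int_\R\frac{|\zeta(\nu)|^2}{1+\nu^2}\,d\nu.
  \end{align*}
  The multiplier $(1+\nu^2)^{-1}$ is the convolution with $\frac12\me{-|t|}$. Therefore
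  \begin{align*}
    \frac12\int_\R\frac{|\zeta(\nu)|^2}{1+\nu^2}\,d\nu
    =\iint_{t,t'<T}\frac{\me{-|t-t'|}+\me{t+t'-2T}}2\,\overline{z(t)}z(t')\,dt\,dt'.
  \end{align*}
  On the other hand, $\langle\phi_b,u\rangle=b^{-1/2}\int_{-\infty}^{\ln b}\me tz(t)\,dt$. Thus $\langle u,\ck_au\rangle$ is the quadratic form in $z$ on $(-\infty,T)$ with the kernel
  \begin{align*}
    \me{t+t'}\Big(\int_{\exp(t\vee t')}^a\frac{db}{b^3}+\frac1{a^2}\Big)=\frac{\me{-|t-t'|}+\me{t+t'-2T}}2.
  \end{align*}
  This proves \eqref{eq:reflected}.

  \emph{Step 3: averaging over the radius.} We integrate \eqref{eq:reflected} against $8\me{8T}dT$ over $T<0$. The result is
  \begin{align*}
    &\int_{-\infty}^0(1-\me{8t})\big(E-c|z|^2\big)\,dt\\
    &\qquad\geq-\Lambda\int_0^1\langle u,\ck_au\rangle\,8a^7\,da-8\int_{-\infty}^0dt\,\me{8t}\int_0^{\pi/2}|v|^2\,d\beta.
  \end{align*}
  It remains to bound $E-c|z|^2$ on the part with weight $\me{8t}$. We use \eqref{eq:trace} with
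  \begin{align*}
    h(\beta):=
    \begin{cases}
      3\tan(3\beta+\frac\pi4-\frac38) & \text{if } \beta\leq1/8,\\
      3/(8\beta) & \text{if } \beta\geq1/8.
    \end{cases}
  \end{align*}
  This function is continuous, and $h(0)>1.3>c$. Moreover, $h^2-h'$ equals $-9$ for $\beta<1/8$ and $33/(64\beta^2)$ for $\beta>1/8$. Dropping $|\partial_tv-v|^2$ from $E$, we find
  \begin{align*}
    E-c|z|^2\geq8\int_0^{\pi/2}|v|^2\,d\beta-\int_{1/8}^{\pi/2}\Big(9+\frac{33}{64\beta^2}\Big)|v|^2\,d\beta.
  \end{align*}
  We integrate this against $\me{8t}dt$ and add it to the averaged inequality. Together with Step~1, this gives \eqref{eq:onebody}.
\end{proof}

\subsection{A weighted Pauli principle}

Consider antisymmetric functions of the variables $x_i$, $i\in I$. For $\phi\in L^2(\R^3)$, let $\mathfrak a^*(\phi)$ and $\mathfrak a(\phi)$ be the fermionic creation and annihilation operators. Their norms are at most $\|\phi\|$, so
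\begin{align}
  \label{eq:pauli}
  \sum_{i\in I}|\phi\rangle\langle\phi|_i=\mathfrak a^*(\phi)\mathfrak a(\phi)\leq\|\phi\|^2.
\end{align}
The following refinement is a Schur test in which only the innermost particle appears.

\begin{lemma}
  \label{weightedpauli}
  Let $\phi\in L^2(\R^3)$ vanish for $|x|\geq b$, let $g:(0,\infty)\to(0,1]$ be nondecreasing, and let $r_I:=\min_{i\in I}|x_i|$. Then, on antisymmetric functions,
  \begin{align*}
    \sum_{i\in I}|\phi\rangle\langle\phi|_i\leq\frac{\one_{r_I<b}}{g(r_I)}\int_{\R^3}g(|x|)\,|\phi(x)|^2\,dx.
  \end{align*}
\end{lemma}

\begin{proof}
  Let $\xi$ be a normalized antisymmetric function of $|I|-1$ variables, and let $A_s:=\{x:\,g(|x|)>s\}$. Denote by $\Pi_s$ the multiplication by the indicator of the event that all particles lie in $A_s$. Since $g$ is monotone, $g(r_I)=\int_0^1\Pi_s\,ds$. Moreover, $\Pi_s\mathfrak a^*(\phi)\xi=\mathfrak a^*(\one_{A_s}\phi)\Pi_s\xi$. Therefore
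  \begin{align*}
    \|g(r_I)^{1/2}\mathfrak a^*(\phi)\xi\|^2\leq\int_0^1\|\one_{A_s}\phi\|^2\,ds=\int_{\R^3} g(|x|)|\phi(x)|^2\,dx.
  \end{align*}
  The function $\mathfrak a^*(\phi)\xi$ vanishes where $r_I\geq b$. So, by the Cauchy--Schwarz inequality,
  \begin{align*}
    |\langle\xi,\mathfrak a(\phi)\psi\rangle|^2=|\langle\mathfrak a^*(\phi)\xi,\psi\rangle|^2
    \leq\Big\langle\frac{\one_{r_I<b}}{g(r_I)}\Big\rangle_\psi\int_{\R^3} g(|x|)|\phi(x)|^2\,dx.
  \end{align*}
  It remains to take the supremum over $\xi$.
\end{proof}

For $q$-fermionic functions we put $r_\sigma:=\min_{i\in I_\sigma}|x_i|$, with $r_\sigma:=\infty$ for an empty group, and
\begin{align}
  \label{eq:defm}
  \cm:=\Big(\sum_{\sigma=1}^qr_\sigma^{-2}\Big)^{1/2},
  \qquad
  \gamma_2:=1.285,\qquad\gamma_q:=\sqrt q\ \text{ for } q\neq2.
\end{align}
The improvement of $\sqrt2$ to $\gamma_2$ is what allows us to reach $Z\alpha=1$.

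\begin{lemma}
  \label{innermost}
  On $q$-fermionic functions, $\sum_{i=1}^N(\ck_a)_i\leq\gamma_q\cm$ for all $a>0$.
\end{lemma}

\begin{proof}
  Let $g$ be as in Lemma~\ref{weightedpauli}. The quantity $\int g(|x|)\phi_b(x)^2\,dx=b^{-1}\int_0^bg$ is nondecreasing in $b$. Hence, for a nonempty group,
  \begin{align}
    \label{eq:tg}
    \sum_{i\in I_\sigma}(\ck_a)_i\leq T_g(r_\sigma),
    \qquad
    T_g(r):=\frac1{g(r)}\int_r^\infty\frac{db}{b^3}\int_0^bg(s)\,ds.
  \end{align}
  For $g=1$ we get $T_g(r)=1/r$. This proves the claim unless $q=2$ and both groups are nonempty.

  In that case we let $g$ depend on the other group, whose variables are only parameters in \eqref{eq:tg}. Let $r$ and $r'$ be the smallest radii in the given group and in the other group. We take $g(s):=1\wedge(s/\lambda)^{1/3}$ with $\lambda:=3r'/4$. Then $\int_0^bg$ equals $\frac34\lambda^{-1/3}b^{4/3}$ for $b\leq\lambda$ and $b-\lambda/4$ for $b\geq\lambda$. Therefore
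  \begin{align*}
    T_g(r)&=\frac9{8r}-\frac1{4\lambda^{2/3}r^{1/3}}\leq\frac9{8r}-\frac1{3r'}&&\text{if } r\leq\lambda,\\
    T_g(r)&=\frac1r-\frac{\lambda}{8r^2}=\frac1r-\frac{3r'}{32r^2}&&\text{if } r\geq\lambda.
  \end{align*}
  We add the bounds for the two groups and estimate the sum pointwise. By symmetry we may assume that $s:=r_1/r_2\leq1$. If $s\leq3/4$, then $r_1$ times the sum is at most
  \begin{align*}
    \frac98+\frac23s-\frac3{32}s^2\leq\frac{147}{128}+\frac{55}{96}s,
  \end{align*}
  because $s^2\geq s-1/4$. If $s\geq3/4$, then it equals
  \begin{align*}
    1+s-\frac3{32}\Big(\frac1s+s^2\Big)\leq\frac{29}{32}(1+s),
  \end{align*}
  because $1/s+s^2\geq1+s$. Both $(147/128)^2+(55/96)^2$ and $2(29/32)^2$ are smaller than $1.65<\gamma_2^2$. By the Cauchy--Schwarz inequality, both bounds are at most $\gamma_2\sqrt{1+s^2}=r_1\gamma_2\cm$.
\end{proof}

\subsection{Many electrons in a half-ball}

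Let $\psi\in C_c^\infty(\R^{3N})$ be $q$-fermionic. Let $\Psi_i(x,y)$ be the value of $\me{-y|p_i|}\psi$ at $x_i=x$, regarded as an $L^2$-function of the other $N-1$ variables. For $\Omega\subseteq\R^4_+$ we define
\begin{align*}
  \ce_\Omega[\psi]:=\sum_{i=1}^N\int_\Omega\|\nabla\Psi_i(x,y)\|^2\,dx\,dy.
\end{align*}
By \eqref{eq:forms}, $\ce_{\R^4_+}[\psi]=\langle\sum_i|p_i|\rangle_\psi$.

\begin{proposition}
  \label{manybody}
  Let $(c,\Lambda)$ be admissible, $D>0$, and $B=\{|x|<D\}$. Then
  \begin{align*}
    \ce_{B^+}[\psi]\geq\Big\langle c\sum_{i=1}^N\frac{\one_{|x_i|<D}}{|x_i|}-\Lambda\gamma_q\cm-\frac{0.9\,q}D\Big\rangle_\psi.
  \end{align*}
\end{proposition}

\begin{proof}
  By scaling we may take $D=1$, and we normalize $\psi$. We apply Proposition~\ref{onebody} in each variable, integrate over the other variables, and sum. Lemma~\ref{innermost} bounds the terms with $\ck_a$.

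  To bound the last term of \eqref{eq:onebody}, we note that $v$ is harmonic in the variables $(r,y)$ and vanishes at $r=0$. More precisely,
  \begin{align*}
    v(t,\beta)=\sqrt{2/\pi}\int_0^\infty\sin(kr)\,\me{-ky}F(k)\,dk,
  \end{align*}
  where $F$ is the sine transform of $v|_{y=0}$, so that $\|F\|\leq\|u\|$. Thus $u\mapsto v(t,\beta)$ is a linear functional on $L^2(\R^3)$ whose squared norm is at most
  \begin{align*}
    \frac2\pi\int_0^\infty\sin^2(kr)\,\me{-2ky}\,dk=\frac{r^2}{2\pi y(r^2+y^2)}=\frac{\me{-t}\cos^2\beta}{2\pi\sin\beta}\leq\frac{\me{-t}}{2\pi\beta}.
  \end{align*}
  By \eqref{eq:pauli}, each group therefore contributes at most
  \begin{align*}
    \int_{-\infty}^0\me{7t}\,dt\int_{1/8}^{\pi/2}\Big(9+\frac{33}{64\beta^2}\Big)\frac{d\beta}{2\pi\beta}
    \leq\frac{9\ln(4\pi)+33/2}{14\pi}<0.9.
  \end{align*}
  Summing over the $q$ groups finishes the proof.
\end{proof}

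\begin{proof}[Proof of Theorem~\ref{fermihardy}]
  We let $D\to\infty$ in Proposition~\ref{manybody} and use Lemma~\ref{admissible}, the bound $\cm^2\leq\sum_i|x_i|^{-2}$, and $0.648\,\gamma_2<5/6$.
\end{proof}

\subsection{A pointwise Lieb--Thirring inequality}

Away from the nuclei we use the energy on vertical half-lines. With $\psi$ and $\Psi_i$ as above, let
\begin{align*}
  \varrho(x,y):=\sum_{i=1}^N\|\Psi_i(x,y)\|^2,
  \qquad
  \tau(x):=\sum_{i=1}^N\int_0^\infty\|\partial_y\Psi_i(x,y)\|^2\,dy.
\end{align*}
In particular, $\varrho(\cdot,0)$ is the electron density of $\psi$.

\begin{lemma}
  \label{pointwiselt}
  Let $L:=\frac{15}{128\pi^2}(\frac53)^4<0.092$. For all $x\in\R^3$, $y\geq0$, and $V>0$,
  \begin{align*}
    V\varrho(x,y)\leq\tau(x)+qLV^4\|\psi\|^2.
  \end{align*}
\end{lemma}

\begin{proof}
  The squared $L^2$-norm of the Poisson kernel at height $y$ is $(2\pi)^{-3}\int\me{-2y|\xi|}d\xi=(8\pi^2y^3)^{-1}$. By \eqref{eq:pauli}, $\varrho(x,y)\leq q\|\psi\|^2/(8\pi^2y^3)$. Let $s_0:=3/(5V)$, and put $h(s):=V/(1-Vs)$ for $s\leq s_0$ and $h(s):=3/(2s)$ for $s\geq s_0$. Then $h$ is continuous, and $h^2-h'=\frac{15}4s^{-2}\one_{s>s_0}$. We apply \eqref{eq:trace} to $s\mapsto\Psi_i(x,y+s)$ and sum over $i$. This gives
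  \begin{align*}
    V\varrho(x,y)\leq\tau(x)+\frac{15}4\int_{s_0}^\infty\varrho(x,y+s)\,\frac{ds}{s^2}
    \leq\tau(x)+\frac{15\,q\|\psi\|^2}{128\pi^2s_0^4},
  \end{align*}
  which is the claim.
\end{proof}

\section{Hardy inequalities for a nucleus}
\label{s:nuclei}

Now the variable is the position $R$ of one nucleus, $P=-i\nabla_R$, and all other particles are fixed. We write $r_i:=|R-x_i|$.

\subsection{A single nucleus}

Let $\Sigma\subset\R^3$ be finite. Let $\cj\subseteq\R^3\times\R^3$ be open and symmetric, with $(R,R)\in\cj$ for all $R\notin\Sigma$. Suppose that $f$ is locally $C^{1,1}$ outside $\Sigma$ and that $(1+|R|)^{-4}f$ is integrable. For $R\notin\Sigma$ we define
\begin{align*}
  \cl_\cj f(R):=\frac1{\pi^2}\,\mathrm{p.v.}\!\int_{\R^3}\one_\cj(R,R')\,\frac{f(R)-f(R')}{|R-R'|^4}\,dR'.
\end{align*}
If $\cj=\R^3\times\R^3$, then $\cl_\cj f=|P|f$.

\begin{lemma}
  \label{supersolution}
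  If $f>0$ and $u\in C_c^\infty(\R^3\setminus\Sigma)$, then $\langle u,|P|u\rangle\geq\int|u|^2f^{-1}\cl_\cj f$.
\end{lemma}

\begin{proof}
  Let a prime denote evaluation at $R'$. Then
  \begin{align*}
    |u-u'|^2\geq|u|^2(1-f'/f)+|u'|^2(1-f/f').
  \end{align*}
  We insert this into the double integral in \eqref{eq:forms}, restricted to the pairs in $\cj$ with $|R-R'|>\eta$. Then we use symmetry and let $\eta\to0$. The principal value converges uniformly on the support of $u$.
\end{proof}

The lower bounds for $f^{-1}\cl_\cj f$ that we use are bounded in modulus by a multiple of $\sum_{z\in\Sigma}|R-z|^{-1}$. By \eqref{eq:kato} and density, the resulting inequalities hold on all of $H^{1/2}(\R^3)$. We will also use the elementary bound
\begin{align}
  \label{eq:square}
  \frac2\pi\,\frac{S_2^2}{S_1}\geq\mu S_2-\frac{\pi\mu^2}8S_1,\qquad S_1>0,\quad S_2,\mu\geq0,
\end{align}
and the fact that, for $\mu=5/6$,
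\begin{align}
  \label{eq:defepsilon}
  \frac{\pi\mu^2}8=\frac{25\pi}{288}=0.2727\ldots<\varepsilon:=\frac4\pi-1=0.2732\ldots
\end{align}

\begin{corollary}
  \label{atomlower}
  We have $\kat(q)\geq1$ for $q\leq2$ and $\kat(q)\geq(1+1/q)\,2/\pi$ for $q\geq3$.
\end{corollary}

\begin{proof}
  Recall that $|P|\,|R|^{-1}=\frac2\pi|R|^{-2}$. Lemma~\ref{supersolution} with $f=\sum_i1/r_i$, together with \eqref{eq:square}, gives
  \begin{align*}
    |P|\geq\frac2\pi\,\frac{\sum_ir_i^{-2}}{\sum_ir_i^{-1}}\geq\mu\Big(\sum_ir_i^{-2}\Big)^{1/2}-\frac{\pi\mu^2}8\sum_ir_i^{-1}.
  \end{align*}
  For $q\leq2$ we take $\mu=5/6$ and add \eqref{eq:fermihardy}, centered at $R$. For $q\geq3$ we take $\Lambda=4/(\pi q)\leq\pi/6$ and $\mu=\Lambda\sqrt q$, and we add \eqref{eq:fermihardyq}.
\end{proof}

\subsection{A nucleus among other nuclei}

The last inequality cannot be summed over many nuclei, because its negative term acts as an unscreened attraction. We need a version in which only the electrons in the Voronoi cell of the nucleus appear. To this end we replace $1/r$ by the potential of a point charge screened by a uniformly charged unit ball,
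\begin{align*}
  \Xi(s):=\Big(\frac1s-\frac32+\frac{s^2}2\Big)\one_{s<1}=\frac{(1-s)_+^2(2+s)}{2s}.
\end{align*}
This function is locally $C^{1,1}$ on $(0,\infty)$. The next lemma is proved in Appendix~\ref{a:auxiliary}.

\begin{lemma}
  \label{profile}
  Let $s=|R|$. Then $|P|\,\Xi(|R|)\geq-1/(\pi s^4)$ for $s\geq1$. For $0<s<1$,
  \begin{align*}
    |P|\,\Xi(|R|)\geq\frac2\pi\Big(\frac1{s^2}-3\Big)
    \qquad\text{and}\qquad
    \Xi(s)\leq\frac{3-s}3\Big(\frac1s-1\Big).
  \end{align*}
\end{lemma}

\begin{proposition}
  \label{nucleus}
  Let $Y\subset\R^3$ be finite and nonempty, and let $x_1,\ldots,x_N\notin Y$. Put $D=D(R):=\frac12\dist(R,Y)$ and $d_i:=\dist(x_i,Y)$. Then, in $L^2(\R^3,dR)$,
  \begin{align}
    \label{eq:nucleus}
    |P|\geq\frac56\bigg(\sum_{i=1}^N\Big(\frac1{r_i}-\frac2D\Big)_+^2\bigg)^{1/2}-\frac{8.2}D-\sum_{i=1}^NQ_i,
  \end{align}
  where
  \begin{align*}
    Q_i:=\Big(\frac{\varepsilon}{r_i}-\frac{0.145}D\Big)\one_{r_i<D}+\frac{\one_{D\leq r_i<d_i}}{20\pi r_i}.
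  \end{align*}
\end{proposition}

\begin{proof}
  Let $d=d(R):=2D(R)$, which is a $1$-Lipschitz function, and let $\delta:=1/60$. We apply Lemma~\ref{supersolution} with $\Sigma=Y\cup\{x_1,\ldots,x_N\}$,
  \begin{align*}
    \cj:=\{(R,R'):\,2|R-R'|<d(R)\wedge d(R')\},
  \end{align*}
  and
  \begin{align*}
    f:=1+\sum_{i=1}^Nf_i,\qquad f_i(R):=3\delta\,\Xi(3r_i/d_i).
  \end{align*}
  We claim that
  \begin{align}
    \label{eq:singlepole}
    \cl_\cj f_i\geq\frac{2\delta d}\pi\Big(\frac1{r_i}-\frac4d\Big)_+^2-e_i,
    \qquad
    e_i:=\frac{24\delta}{\pi D}\one_{r_i<D}+\frac{3\delta}{\pi r_i}\one_{D\leq r_i<d_i}.
  \end{align}
  Write $r=r_i$ and $s=3r/d_i$, and note that $|d-d_i|\leq r$. Every pair with $|R-R'|<d/3$ belongs to $\cj$. Since $f_i\geq0$, it follows that
  \begin{align}
    \label{eq:truncation}
    \cl_\cj f_i\geq|P|f_i-\frac{f_i}{\pi^2}\int_{|z|\geq d/3}\frac{dz}{|z|^4}=|P|f_i-\frac{12}{\pi d}f_i.
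  \end{align}
  If $s\geq1$, then $f_i(R)=0$ and $d\leq4r$, so the positive part in \eqref{eq:singlepole} vanishes. We distinguish three cases.

  Let $s\geq3$. If $f_i(R')\neq0$, then $|R-R'|>2d_i/3$ and $d(R')<4d_i/3$, so $(R,R')\notin\cj$. Hence $\cl_\cj f_i(R)=0$.

  Let $1\leq s<3$. By \eqref{eq:truncation} and Lemma~\ref{profile}, $\cl_\cj f_i\geq-9\delta/(\pi d_is^4)$. This is at least $-3\delta/(\pi r)$. If $r<D$, then $d_i>D$, and it is also at least $-9\delta/(\pi D)$.

  Let $s<1$. Then $d\geq d_i(3-s)/3$, so \eqref{eq:truncation} and Lemma~\ref{profile} yield
  \begin{align*}
    \cl_\cj f_i\geq\frac{18\delta}{\pi d_i}\Big(\frac1{s^2}-3-2\Big(\frac1s-1\Big)\Big)
    =\frac{2\delta}\pi\,\frac{(d_i-3r)^2}{d_i\,r^2}-\frac{36\delta}{\pi d_i}.
  \end{align*}
  The function $\lambda\mapsto(\lambda-3r)_+^2/\lambda$ is nondecreasing on $(0,\infty)$, and $d_i\geq d-r$. So $(d_i-3r)^2/d_i\geq(d-4r)_+^2/d$. Moreover, $3r<d_i\leq d+r$ gives $r<D$, and $d\leq d_i+r<4d_i/3$ gives $d_i>3D/2$. This completes the proof of \eqref{eq:singlepole}.

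  Next, $\Xi(s)\leq(1/s-1)_+$ implies $f_i\leq\delta(d_i/r_i-3)_+\leq\delta d\,(1/r_i-1/D)_+$. Let
  \begin{align*}
    S_1:=\frac{30}D+\sum_i\Big(\frac1{r_i}-\frac1D\Big)_+,
    \qquad
    S_2:=\bigg(\sum_i\Big(\frac1{r_i}-\frac2D\Big)_+^2\bigg)^{1/2}.
  \end{align*}
  Then $1\leq f\leq\delta d\,S_1$. Since $\cl_\cj1=0$, we get from \eqref{eq:singlepole}, \eqref{eq:square}, and \eqref{eq:defepsilon} that
  \begin{align*}
    \frac{\cl_\cj f}f\geq\frac2\pi\,\frac{S_2^2}{S_1}-\sum_ie_i\geq\frac56S_2-\varepsilon S_1-\sum_ie_i.
  \end{align*}
  This implies \eqref{eq:nucleus}, because $30\varepsilon<8.2$ and $\varepsilon-2/(5\pi)>0.145$.
\end{proof}

\section{Proof of Theorem~\ref{mainresult}}
\label{s:proof}

By Subsection~\ref{ss:preliminaries}, we may assume that all charges equal $Z=1/\alpha$ and work with $2$-fermionic functions. The case $K=0$ is trivial, and the case $K=1$ follows from Corollary~\ref{atomlower}. So let $K\geq2$. Let $\cm_k$ be the function in \eqref{eq:defm} with distances measured from $R_k$. For $x\in\Gamma_k$ and $r=|x-R_k|$, we define
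\begin{align*}
  V(x):=
  \begin{cases}
    4/(\pi r) & \text{if } r<D_k,\\
    1.15/r & \text{if } r\geq D_k,
  \end{cases}
  \qquad
  Q(x):=
  \begin{cases}
    \varepsilon/r-0.145/D_k & \text{if } r<D_k,\\
    1/(20\pi r) & \text{if } r\geq D_k.
  \end{cases}
\end{align*}

\emph{The electrons.} Fix the nuclear positions. The half-balls $B_k^+$ are disjoint, and they do not meet the vertical half-lines above $\R^3\setminus\bigcup_kB_k$. Hence
\begin{align*}
  \Big\langle\sum_i|p_i|\Big\rangle_\psi\geq\sum_k\Big(\ce_{B_k^+}[\psi]+\int_{\Gamma_k\setminus B_k}\tau(x)\,dx\Big).
\end{align*}
To the first term we apply Proposition~\ref{manybody} with $(c,\Lambda)=(4/\pi,\,0.648)$. To the second term we apply Lemma~\ref{pointwiselt} with $y=0$ and $V=V(x)$. By \eqref{eq:threepi},
\begin{align*}
  2L\int_{\Gamma_k\setminus B_k}V^4\leq\frac{2\cdot0.092\cdot1.15^4\cdot3\pi}{D_k}<\frac{3.1}{D_k}.
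\end{align*}
Since $2\cdot0.9+3.1=4.9$, we obtain
\begin{align}
  \label{eq:final1}
  \sum_i|p_i|\geq\sum_iV(x_i)-\sum_k\Big(\frac56\cm_k+\frac{4.9}{D_k}\Big).
\end{align}

\emph{The nuclei.} We apply Proposition~\ref{nucleus} in the variable $R_k$, with $Y=\{R_l:\,l\neq k\}$. The condition $r_i<d_i$ then says that $x_i\in\Gamma_k$, so $Q_i=Q(x_i)\one_{\Gamma_k}(x_i)$. In the first sum in \eqref{eq:nucleus} we keep only the innermost electron of each of the two groups. By the triangle inequality, the square root is at least $\cm_k-2\sqrt2/D_k$. Since $\frac56\cdot2\sqrt2<2.4$, summing over $k$ gives
\begin{align}
  \label{eq:final2}
  \sum_k|P_k|\geq-\sum_iQ(x_i)+\sum_k\Big(\frac56\cm_k-\frac{10.6}{D_k}\Big).
\end{align}

\emph{The Coulomb energy.} We use Theorem~\ref{electrostatic} with $\lambda=0.9$. Since $Z\alpha=1$ and $\alpha\leq1/128$,
\begin{align*}
  \frac{\alpha Z^2}8\geq16,\qquad
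  \alpha\Big(\sqrt{2Z}+\frac12\Big)\leq\frac{33}{256}<0.13,\qquad
  \frac{\alpha}{2(1-\lambda^2)}<0.03.
\end{align*}
As $0.13/0.9<0.145$, we have $\alpha W\leq1/r+0.145/D_k=V-Q$ in $B_k$. In $\Gamma_k\setminus B_k$ we have $\alpha W\leq1.13/r\leq V-Q$, because $1/(20\pi)<0.02$. Therefore
\begin{align}
  \label{eq:final3}
  \alpha V_C\geq-\sum_i\big(V(x_i)-Q(x_i)\big)+\sum_k\frac{16}{D_k}.
\end{align}

Adding \eqref{eq:final1}, \eqref{eq:final2}, and \eqref{eq:final3}, we arrive at $\ch_{N,K}\geq\frac12\sum_k1/D_k\geq0$.
\qed

\section{Proof of Theorem~\ref{threshold}}
\label{s:threshold}

\subsection{Bounds on $\kat$ and instability}

The lower bounds in (1) are Corollary~\ref{atomlower}. For the upper bounds, let $\chi,\phi\in C_c^\infty(\R^3)$ be real and normalized.

First take $N=1$ and $\psi=\chi(R)\phi(x-R)$. Since $|P|\leq|P+p|+|p|$, the form in \eqref{eq:atomic} is at most $\langle|p|\rangle_\chi+\langle2|p|-\kappa/|x|\rangle_\phi$. If $\kappa>4/\pi$, then the second term is negative for some $\phi$, by the sharpness of \eqref{eq:kato}. The first term can be made arbitrarily small. So $\kat(q)\leq4/\pi$.

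Next take $N=q$ and $\psi=\chi(R)\prod_{i=1}^q\phi(x_i-R)$, which is $q$-fermionic. Since $\int\phi\nabla\phi=0$, we have $\langle P^2\rangle_\psi=\|\nabla\chi\|^2+q\|\nabla\phi\|^2$. So the form in \eqref{eq:atomic} is at most
\begin{align*}
  \big(\|\nabla\chi\|^2+q\|\nabla\phi\|^2\big)^{1/2}+q\,\big\langle|p|-\kappa/|x|\big\rangle_\phi.
\end{align*}
If $\kappa>2/\pi$, then this is negative for a suitable $\phi$ and all large $q$. This proves (1).

If $\kappa>\kat(q)$, then the form in \eqref{eq:atomic} is negative for some $N$ and some test function $\psi$. For small $\alpha$, it remains negative when we add $\alpha\sum_{i<j}|x_i-x_j|^{-1}$. Thus $\langle\ch_{N,1}\rangle_\psi<0$ if $Z_1\alpha\geq\kappa$. Since $H_{N,1}\leq\ch_{N,1}$ and $\ch_{N,1}$ is homogeneous, dilating $\psi$ proves (3).

\subsection{Stability below $\kat$}

Define $\theta\in(0,1)$ by $\kappa=(1-\theta)\kat(q)$. We may assume that $\alpha\leq1$, that all charges equal $Z=\kappa/\alpha$, and that $K\geq2$. The letter $C$ denotes constants which depend only on $\kappa$ and $q$. Let $\psi$ be a $q$-fermionic test function as in Subsection~\ref{ss:preliminaries}.

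\emph{Step 1: selecting the electrons of one atom.} Fix $k$. Write $R=R_k$, $r_i=|x_i-R|$, and $d=d(R)=2D_k$, and let $n_k$ be the number of electrons in $B_k$. Choose a smooth function $\eta:[0,\infty)\to[0,\pi/2]$ with $\eta=0$ on $[0,1/8]$ and $\eta=\pi/2$ on $[1/4,\infty)$. For $J\subseteq\{1,\ldots,N\}$, let
\begin{align*}
  \eta_i:=\eta(r_i/d),\qquad\chi_J:=\prod_{i\in J}\cos\eta_i\prod_{i\notin J}\sin\eta_i.
\end{align*}
Then $\sum_J\chi_J^2=1$. The function $\chi_J\psi$ is Lipschitz, has compact support, and is $q$-fermionic in the variables $x_i$, $i\in J$. We apply \eqref{eq:atomic} to it, in these variables and $R$, and sum over $J$. Since $\eta_j$ commutes with $|p_i|$ for $j\neq i$, we get
\begin{align}
  \label{eq:selected}
  \sum_J\langle|P_k|\rangle_{\chi_J\psi}+\sum_i\langle|p_i|\rangle_{\psi\cos\eta_i}
  \geq\kat(q)\Big\langle\sum_i\frac{\one_{r_i\leq D_k/4}}{r_i}\Big\rangle_\psi.
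\end{align}

\emph{Step 2: the localization error of the nucleus.} Let a prime denote evaluation at $R'$ instead of $R$, and put $\Pi:=\sum_J\chi_J\chi_J'=\prod_i\cos(\eta_i-\eta_i')\in[0,1]$. Then
\begin{align*}
  \sum_J|\chi_J\psi-\chi_J'\psi'|^2
  &=|\psi-\psi'|^2+2(1-\Pi)\re(\overline\psi\psi')\\
  &\leq|\psi-\psi'|^2+(1-\Pi)\big(|\psi|^2+|\psi'|^2\big).
\end{align*}
Suppose that $|R-R'|\leq d/8$. Then $\eta_i=\eta_i'=\pi/2$ if $x_i\notin B_k$, and $|\eta_i-\eta_i'|\leq C|R-R'|/d$ if $x_i\in B_k$. Hence $1-\Pi\leq Cn_k|R-R'|^2/d^2$. For the remaining $R'$ we use $1-\Pi\leq1$. By \eqref{eq:forms} and the symmetry of $\Pi$,
\begin{align}
  \label{eq:locnucleus}
  \sum_J\langle|P_k|\rangle_{\chi_J\psi}\leq\Big\langle|P_k|+C\,\frac{1+n_k}{D_k}\Big\rangle_\psi.
\end{align}

\emph{Step 3: the localization error of the electrons.} Fix the nuclear positions. The function $\Psi_i(x,y)\cos\eta\big(|(x-R,y)|/d\big)$ is an extension of $\psi\cos\eta_i$ which vanishes outside $B_k^+$. By the minimizing property of the harmonic extension,
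\begin{align}
  \label{eq:locelectron}
  \sum_i\langle|p_i|\rangle_{\psi\cos\eta_i}\leq(1+\theta)\,\ce_{B_k^+}[\psi]+\frac C{D_k^2}\int_{B_k}dx\int_0^{D_k}dy\,\varrho(x,y).
\end{align}

\emph{Step 4: conclusion.} We insert \eqref{eq:locnucleus} and \eqref{eq:locelectron} into \eqref{eq:selected}, multiply by $1-\theta$, and sum over $k$. Since the $B_k^+$ are disjoint, this uses at most the fraction $1-\theta^2$ of the kinetic energy of the electrons. The rest is at least $\theta^2\int\tau$. Now we add $\alpha V_C$ and use Theorem~\ref{electrostatic} with $\lambda=1/2$. In $\Gamma_k$, with $r=|x-R_k|$,
\begin{align*}
  \alpha W(x)-\frac{\kappa\,\one_{r\leq D_k/4}}r+\frac{C\,\one_{r<D_k}}{D_k}\leq V(x):=\frac{C_1}{r\vee D_k},
\end{align*}
where $C_1$ is a large constant depending only on $\kappa$ and $q$. It follows that $\langle\ch_{N,K}\rangle_\psi$ is at least the integral, over the nuclear positions, of
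\begin{align*}
  &\theta^2\int_{\R^3}\tau-\int_{\R^3}V\varrho(\cdot,0)-\sum_k\frac1{D_k}\int_0^{D_k}dy\int_{B_k}V\varrho(\cdot,y)\\
  &\qquad+\Big(\frac{\kappa^2}{8\alpha}-C\Big)\sum_k\frac{\|\psi\|^2}{D_k}.
\end{align*}
Here the norm is taken in the electron variables. Lemma~\ref{pointwiselt}, applied with $2V(x)/\theta^2$, gives
\begin{align*}
  V(x)\varrho(x,y)\leq\tfrac12\theta^2\tau(x)+CV(x)^4\|\psi\|^2.
\end{align*}
We use this in both negative terms and note that $\int V^4\leq C\sum_k1/D_k$. The result is
\begin{align*}
  \ch_{N,K}\geq\Big(\frac{\kappa^2}{8\alpha}-C\Big)\sum_k\frac1{D_k},
\end{align*}
which is nonnegative for small $\alpha$. This proves (2).
\qed

\appendix

\section{Proofs of auxiliary statements}
\label{a:auxiliary}

\subsection{Proof of Lemma~\ref{admissible}}

Let $z=\nu^2$. By the partial fraction expansion of $\coth$ and the bound $z+4n^2\leq n^2(z+4)$,
\begin{align*}
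  \nu\coth\frac{\pi\nu}2=\frac2\pi+\frac4\pi\sum_{n\geq1}\frac z{z+4n^2}
  \geq\frac2\pi+\frac{2\pi}3\,\frac z{z+4}\geq\frac2\pi+\frac\pi6\,\frac z{z+1}.
\end{align*}
As $2/\pi+\pi/6<4/\pi$, the last bound proves the claim for $(2/\pi+\Lambda,\Lambda)$. For the pair $(4/\pi,\,0.648)$ we use the middle bound and multiply by $(z+1)(z+4)$. It then suffices to note that, for $z\geq0$,
\begin{align*}
  \frac{2\pi}3z(z+1)+0.648\,(z+4)-\frac2\pi(z+1)(z+4)\geq1.45z^2-0.45z+0.045>0.
\end{align*}
The first inequality holds coefficient by coefficient. The second one holds because $0.45^2<4\cdot1.45\cdot0.045$.
\qed

\subsection{Proof of Lemma~\ref{profile}}

By Newton's theorem, $\Xi(|R|)$ is $|R|^{-1}$ minus the average of $|R-z|^{-1}$ over $|z|<1$. Since $|P|\,|R|^{-1}=\frac2\pi|R|^{-2}$, we get
\begin{align*}
  |P|\,\Xi(|R|)=\frac2\pi\Big(\frac1{s^2}-G(s)\Big),
  \qquad
  G(s):=\frac3{4\pi}\int_{|z|<1}\frac{dz}{|R-z|^2}.
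\end{align*}
By rearrangement, $G(s)\leq G(0)=3$. The average of $|R-z|^{-2}$ over the sphere $|z|=b<s$ equals $\sum_{n\geq0}b^{2n}s^{-2n-2}/(2n+1)$. So, for $s\geq1$,
\begin{align*}
  G(s)-\frac1{s^2}=\sum_{n\geq1}\frac{3\,s^{-2n-2}}{(2n+1)(2n+3)}\leq\frac1{2s^4}.
\end{align*}
Finally, the bound on $\Xi$ is equivalent to $3(1-s)(2+s)\leq2(3-s)$, that is, to $s+3s^2\geq0$.
\qed

\end{document}
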